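\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\newtheoremstyle{claimstyle}{}{}{\normalfont}{}{\itshape}{.}{ }{\thmnote{#3}}
\theoremstyle{claimstyle}
\newtheorem*{varclaim}{}
\newenvironment{claim}[1][Claim]{\begin{varclaim}[#1]}{\end{varclaim}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\RS}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
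\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\hm}{hm}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}

\begin{document}
\title{Characterising Fatou's associates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F10; Secondary 30D05, 30J05, 30C85}
\keywords{holomorphic dynamics, inner functions, logarithmic capacity}

\begin{abstract}
Let $f$ be a transcendental entire function, let $V\subsetneq\C$ be a simply-connected domain, and let $U$ be a component of $f^{-1}(V)$. Riemann maps turn $f\colon U\to V$ into an inner function $g$. Evdoridou, Rempe and Sixsmith described the singularities of $g$ when the singular values of $f$ in $V$ form a compact set.

We drop this assumption and determine all inner functions that arise. They are those whose hyperbolic derivative tends to $1$ along radii, uniformly outside sets of arbitrarily small logarithmic capacity. We extend the correspondence between singularities and accesses to infinity, and show that in general any compact subset of the circle can be the set of singularities. For an invariant Fatou component of a function in the class $\B$, from which infinity is accessible, we bound the number of singularities by the number of tracts, wherever the singular values lie.

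We also answer a question of Lyubich for non-M\"obius inner functions with a compact set of singular values: such a function models an invariant Fatou component if and only if its singularities have zero capacity. In particular, there are hyperbolic and simply parabolic Baker domains of every finite degree.
\end{abstract}
\maketitle

\section{Introduction}

Our starting point involves no dynamics. Let $f$ be a transcendental entire function, $V\subsetneq\C$ a simply-connected domain, and $U$ a component of $f^{-1}(V)$. If $\phi\colon\D\to U$ and $\psi\colon\D\to V$ are conformal isomorphisms, then
\begin{equation}\label{eq:g}
 g=\psi^{-1}\circ f\circ\phi\colon\D\to\D
\end{equation}
is an \emph{inner function}: its radial limits have modulus one almost everywhere on $S^1=\partial\D$. We call $g$ \emph{associated} to $f$. The points of $S^1$ across which $g$ has no holomorphic extension are its \emph{singularities}; they form a compact set $\Sing(g)$. Recall that the accesses to infinity in $U$ correspond to the points $\zeta\in S^1$ at which $\phi(r\zeta)\to\infty$ as $r\to1$; see \cite{BFJK}.

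Write $S(f)$ for the set of singular values of $f$. Evdoridou, Rempe and Sixsmith \cite[Theorem~1.2]{ERS} treated the case where $S(f)\cap V$ is compact. They proved that the singularities of $g$ then correspond to the accesses to infinity in $U\cap f^{-1}(D)$, where $D\Subset V$ is a Jordan domain containing $S(f)\cap V$. They also commented on the difficulty of finding general principles once singular values accumulate on $\partial V$. Our first result gives such a principle, together with its converse. We write $\capa$ for logarithmic capacity, and
\[ \|Dg(z)\|=\frac{(1-|z|^2)\,|g'(z)|}{1-|g(z)|^2}\le1 \]
for the hyperbolic derivative of $g$.

\begin{theorem}\label{theo:main}
An inner function $g$ is associated to some transcendental entire function if and only if it satisfies the following condition.
\begin{enumerate}
\item[\textup{(Q)}] For every $\eps>0$ there is an open set $O\subset S^1$ with $\capa O<\eps$ such that $\|Dg(r\zeta)\|\to1$ as $r\to1$, uniformly for $\zeta\in S^1\setminus O$.
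\end{enumerate}
\end{theorem}

Heins \cite{Heins86} showed that the same convergence, without any exceptional set, characterises finite Blaschke products; see \cite{KRR} for a local version.

We next describe what survives of the correspondence with accesses. Let $S(g)\subset\D$ be the complement of the largest open set over which $g$ is a covering map, and set $\Sigma(g)=\overline{S(g)}\cap S^1$. Since $S(g)\subset\psi^{-1}(S(f)\cap V)$, the hypothesis of \cite{ERS} forces $\Sigma(g)=\emptyset$.

\begin{theorem}\label{theo:sing}
Let $g$ be as in \eqref{eq:g}.
\begin{enumerate}[(a)]
\item Suppose that $\zeta\in S^1$, and that $g(r\zeta)$ has no limit point in $\Sigma(g)$ as $r\to1$. Then $\zeta$ is a singularity if and only if $\phi(r\zeta)\to\infty$ while $f(\phi(r\zeta))$ stays in a compact subset of $V$.
\item If $\Sigma(g)$ has zero capacity, then so does $\Sing(g)$.
\end{enumerate}
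\end{theorem}

The conclusion of (b) is exact, and it fails completely for general $\Sigma(g)$.

\begin{cor}\label{cor:sharp}\mbox{}
\begin{enumerate}[(a)]
\item Every inner function with $\capa\Sing(g)=0$ is associated to a transcendental entire function, with $V=\D$. So, when $\capa\Sigma(g)=0$, an inner function $g$ is associated to such a function if and only if $\capa\Sing(g)=0$.
\item Every Blaschke product whose zeros satisfy $\sum_n 1/\log\frac{2}{1-|a_n|}<\infty$ is associated to a transcendental entire function. In particular, every compact subset of $S^1$ is the set of singularities of an associated inner function.
\end{enumerate}
\end{cor}

\begin{remarks}\mbox{}
\begin{enumerate}[(a)]
\item The accesses to infinity form a set of zero capacity, by a theorem of Beurling \cite{Beurling}. So in general most singularities need not be accesses.
\item For postsingularly separated Fatou components, Jov\'e and Fagella \cite[Theorem~C]{JF} showed that the singularities are accesses to infinity and have zero measure. Their hypothesis confines $\Sigma(g)$ to the accesses, so Theorem~\ref{theo:sing}(b) applies in their setting. For a measure-zero result under a different dynamical hypothesis, see \cite[Theorem~B]{Jove}.
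\end{enumerate}
\end{remarks}

We turn to dynamics. If $U=V$ is a forward-invariant Fatou component of $f$ and $\phi=\psi$, then $g$ is called \emph{dynamically associated} to $f$. The class $\B$ consists of the transcendental entire functions for which $S(f)$ is bounded. The \emph{tracts} of $f\in\B$ are the components of $\{|f|>R\}$, for large $R$. The number of singularities of $g$ was bounded by the number of tracts in \cite{EFJS} for hyperbolic $f$, and in \cite[Corollary~1.3]{ERS} for $f\in\B$ whose singular values all lie in the Fatou set. We allow them to lie anywhere.

\begin{theorem}\label{theo:tracts}
Suppose that $f\in\B$ has $N$ tracts, and that $U$ is a forward-invariant Fatou component from which infinity is accessible. Then a dynamically associated inner function has at most $N$ singularities.
\end{theorem}

This contains \cite[Corollary~1.3]{ERS}, since in that setting any singularity provides an access to infinity. Equality holds for functions of disjoint type \cite{EFJS}. By the Denjoy--Carleman--Ahlfors theorem, $N$ is at most twice the order of $f$.

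Lyubich asked which inner functions are dynamically associated to entire functions; see \cite{ERS}. Finite Blaschke products whose Julia set is $S^1$ are realised in \cite[Theorem~1.4]{ERS}. In infinite degree, inner functions have been computed for particular families, most recently by Betsakou \cite{Betsakou}. We settle the question when $S(g)$ is compact, apart from M\"obius maps.

\begin{theorem}\label{theo:dyn}
Let $g$ be an inner function, not a M\"obius transformation, such that $S(g)$ is compact. Then $g$ is dynamically associated to a transcendental entire function if and only if $\capa\Sing(g)=0$. If $g$ has no fixed point in $\D$, then the Fatou component can be taken to be a Baker domain.
\end{theorem}

\begin{cor}\label{cor:baker}
Every finite Blaschke product of degree at least two is dynamically associated to a transcendental entire function. There exist hyperbolic Baker domains, and simply parabolic Baker domains, of every finite degree $d\ge2$.
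\end{cor}

For the last claim, apply Theorem~\ref{theo:dyn} to the maps $2z-\sum_{j=1}^{d-1}(z-j)^{-1}$ and $z+1-\sum_{j=1}^{d-1}(z-j)^{-1}$ of the upper half-plane $\HH$. This answers a question of Fagella and Henriksen \cite{FH}, which is also raised in \cite[Section~4]{ERS} and in \cite{Betsakou}.

Two questions remain open. We do not know whether accessibility of infinity can be omitted from Theorem~\ref{theo:tracts}. Also, while (Q) is necessary for $g$ to be dynamically associated, we do not characterise such $g$ when $S(g)$ is not compact.

\section{Inverse branches and the hyperbolic derivative}\label{sec:branches}

In this section we show that (Q) is necessary, and derive the consequences of (Q) that are needed later. We write $d$ for hyperbolic distance (of curvature $-1$), $B(z,s)$ for hyperbolic discs, $[z,z']$ for geodesic segments, $\hm$ for harmonic measure in $\D$, and $\E(u)=\int|\nabla u|^2$. The letter $K$ denotes constants that may change from line to line.

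A \emph{cut-off sequence} is a sequence of locally Lipschitz functions $u_n\colon\D\to[0,1]$ such that $u_n\to1$ locally uniformly and $\E(u_n)\to0$. We use three classical facts; see \cite[Chapter~9]{Pom} and \cite[Chapters~2 and~3]{EKMR}.
\begin{enumerate}[(C1)]
\item If $O_n\subset S^1$ are open and $\capa O_n\to0$, then there is a cut-off sequence with $u_n(z)=0$ whenever $\hm(z,O_n)\ge1/2$. (Take $u_n=\max(0,1-2p_n)$, where $p_n\geq0$ is the equilibrium potential of $O_n$, normalised to equal $1$ there.)
\item A compact set $E\subset S^1$ has zero capacity if and only if there is a cut-off sequence each of whose members vanishes near $E$.
\item (Beurling.) If $h$ is holomorphic in $\D$ and $\E(h)<\infty$, then the capacity of $\{\zeta\colon\sup_r|h(r\zeta)|>t\}$ tends to zero as $t\to\infty$.
\end{enumerate}

Let $g$ be an inner function. Define $\rho(z)$ to be the supremum of all $s$ such that a branch of $g^{-1}$ on $B(g(z),s)$ takes $g(z)$ to $z$; at critical points, set $\rho=0$.

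\begin{lemma}\label{lem:rho}
We have $\rho(z')\ge\rho(z)-d(z,z')$ and $\|Dg(z)\|\ge\tanh(\rho(z)/2)$. Moreover, $\|Dg(z_k)\|\to1$ if and only if $\rho(z_k)\to\infty$.
\end{lemma}
\begin{proof}
If $d(z,z')<\rho(z)$, then $g([z,z'])\subset B(g(z),\rho(z))$ by the Schwarz lemma. So the branch at $z$ takes $g(z')$ to $z'$, which gives the first inequality. The second is the Schwarz lemma for this branch. Finally, suppose that $\|Dg(z_k)\|\to1$, and compose with automorphisms so that $z_k$ and $g(z_k)$ move to $0$. Every limit of the resulting maps is a rotation, so $\rho(z_k)\to\infty$ by Rouch\'e's theorem.
\end{proof}

\begin{proposition}\label{prop:nec}
Every inner function of the form \eqref{eq:g} satisfies \textup{(Q)}.
\end{proposition}
\begin{proof}
Suppose that $|z_k|\to1$ and that $\phi(z_k)$ converges to a finite point $p$. Then $p\in\partial U$ and $f(p)\in\partial V$. The map $f$ is a covering from a punctured neighbourhood of $p$ onto a punctured disc $\Delta^*$ around $f(p)$. For fixed $s$, the Euclidean diameter of $\psi(B(g(z_k),s))$ tends to zero by Koebe's theorem. So for large $k$ this simply-connected subset of $V$ lies in $\Delta^*$, and carries a branch of $f^{-1}$ through $\phi(z_k)$. Hence $\rho(z_k)\to\infty$.

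It follows that $\|Dg(r\zeta)\|\to1$ uniformly outside $O_t=\{\zeta\colon\sup_r|\phi(r\zeta)|>t\}$, and it remains to see that $\capa O_t\to0$. Take $b\notin U$. Then $\sqrt{\phi-b}$ omits a disc, with centre $c$ and radius $\delta$ say. The function $L=1+\log\bigl((\sqrt{\phi-b}-c)/\delta\bigr)$ is univalent, $\Re L\ge1$, and $L(\D)$ meets each vertical line in a set of length at most $2\pi$. So $\E(\log L)<\infty$. Since $|\log L|$ is large wherever $|\phi|$ is large, the claim follows from (C3).
\end{proof}

Let $a\in\D$ with $\rho(a)>1$. By a \emph{lift from $a$} we mean a curve starting at $a$ that $g$ maps homeomorphically onto a geodesic segment $[g(a),w]$. Let $\Omega_a$ be the set of $w$ for which there is such a lift with $\rho>1$ along it, and let $\beta_a(w)$ be its endpoint. Corresponding points of $[g(a),w]$ and $[g(a),w']$ are at most $d(w,w')$ apart. Applying the local inverse branches along the lift, we see that
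\begin{equation}\label{eq:open}
\text{if $\rho\ge1+\delta$ on the lift of $[g(a),w]$, then $B(w,\delta)\subset\Omega_a$,}
\end{equation}
and that $\beta_a$ agrees on this disc with the local branch at $\beta_a(w)$. So $\Omega_a$ is open, and $\beta_a$ is a holomorphic branch of $g^{-1}$. Set $\alpha=\tanh(1/2)$ and, for integers $m\ge1$,
\[ H_m=\{z\in\D\colon 1-|g(u)|\le m(1-|u|)^{\alpha}\text{ for all }u\in[0,z]\}. \]

\begin{lemma}\label{lem:lifts}
There is an absolute constant $M$ such that the following hold.
\begin{enumerate}[(a)]
\item For each $a$ there is $m$ such that every lift from $a$ along which $\rho\ge1$ ends in $H_m$.
\item If $\rho\ge M+2$ on $[a,z]$, then $z$ is the endpoint of a lift from $a$ along which $\rho\ge2$.
\item For each $m$ there is $K$ with the following property. For every $\zeta\in S^1$ there is $\xi\in S^1$ such that $|g(z)-\xi|\le K|z-\zeta|^{\alpha}$ for all $z\in H_m$.
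\end{enumerate}
\end{lemma}
\begin{proof}
Let $\gamma$ be a lift from $a$ to $z$ along which $\rho\ge1$. By Lemma~\ref{lem:rho},
\[ \alpha\, d(u,u')\le d(g(u),g(u'))\le d(u,u')\quad\text{for }u,u'\in\gamma. \]
So $\gamma$ is a quasi-geodesic with absolute constants. By the Morse lemma \cite[Theorem~III.H.1.7]{BH}, its Hausdorff distance from $[a,z]$ is at most an absolute constant $M$. Each $u\in[0,z]$ is therefore within distance $M+d(0,a)$ of $\gamma$. This gives $d(0,g(u))\ge\alpha\, d(0,u)-K$, where $K$ depends only on $g$ and $a$, and (a) follows.

For (b), suppose that the conclusion holds at $z'\in[a,z]$, as it does at $a$. Let $z''\in[a,z]$ with $d(z',z'')<1$. By \eqref{eq:open}, $z''$ is the endpoint of a lift from $a$ along which $\rho>1$. This lift is within distance $M$ of $[a,z'']$, so in fact $\rho\ge2$ on it. We reach $z$ in finitely many such steps.

For (c), note that $|g'(u)|\le2m(1-|u|)^{\alpha-1}$ on $H_m$. Let $z,z'\in H_m$, and set $t=|z-z'|+(1-|z|)+(1-|z'|)$. We claim that
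\[ |g(z)-g(z')|+1-|g(z')|\le Kt^{\alpha}. \]
We may assume that $t<1/2$. The points $u\in[0,z]$ and $u'\in[0,z']$ of modulus $1-t$ are a bounded hyperbolic distance apart. So $|g(u)-g(u')|\le K(1-|g(u)|)\le Kt^{\alpha}$, and integrating $|g'|$ along the two radii proves the claim. Now choose $z_k'\in H_m$ with $|z_k'-\zeta|\to\dist(\zeta,H_m)$, and let $\xi$ be a limit of points of $S^1$ nearest to $g(z_k')$. For $z\in H_m$ and $z'=z_k'$ we have $t\le4|z-\zeta|+o(1)$, and (c) follows.
\end{proof}

\begin{lemma}\label{lem:cutoff}
If $g$ satisfies \textup{(Q)}, then there is a cut-off sequence $(v_n)$ such that each set $G_n=\{v_n>0\}$ has the following property. There are $r<1$ and finitely many points $a$ such that every $z\in G_n$ with $|z|\ge r$ is the endpoint of a lift, from one of these points, along which $\rho\ge2$. In particular, $g$ has bounded valence on $G_n$.
\end{lemma}
\begin{proof}
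Let $O_n$ be as in (Q) for $\eps=1/n$, put $A=S^1\setminus O_n$, and take $v_n$ from (C1). If $z\in G_n$, then $\hm(z,A)>1/2$. So there is $\zeta\in A$ with $d(z,|z|\zeta)\le K$, where $K\ge1$ is absolute. Choose $r$ such that $\rho(t\zeta)\ge M+2+K$ for all $t\ge r$ and $\zeta\in A$. Then choose a finite set of points $a$ that comes within distance $1$ of every point of $rA$. If $|z|\ge r$ and $d(a,r\zeta)\le1$, then $[a,z]$ is within distance $K$ of $[r\zeta,|z|\zeta]$, and Lemma~\ref{lem:lifts}(b) applies. The last claim holds because such a point $z$ equals $\beta_a(g(z))$.
\end{proof}

\section{Singularities, accesses and tracts}\label{sec:sing}

This section contains the proofs of Theorems~\ref{theo:sing} and~\ref{theo:tracts}. The first lemma is related to \cite[Section~4]{Jove}.

\begin{lemma}\label{lem:regular}
Let $g$ be an inner function. If $r_k\to1$ and $g(r_k\zeta)\to\xi\in S^1\setminus\Sigma(g)$, then $\zeta\notin\Sing(g)$.
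\end{lemma}
\begin{proof}
Take a disc $\Delta\ni\xi$, with boundary orthogonal to $S^1$, that avoids $S(g)$ and $g(0)$. For large $k$ there is a branch $\beta_k$ of $g^{-1}$ on $\Delta\cap\D$ taking $w_k=g(r_k\zeta)$ to $r_k\zeta$. Since $|\beta_k(w)|\to1$ as $|w|\to1$, it extends by reflection to a univalent function on $\Delta$. By the Schwarz lemma, $|\beta_k'(w_k)|\ge(1-r_k^2)/(1-|w_k|^2)$, which is much larger than $1-r_k$. So $\zeta\in\beta_k(\Delta)$ for large $k$, by Koebe's theorem, and $\beta_k^{-1}$ extends $g$ across $\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:sing}]
If $g(r\zeta)$ stays in a compact subset of $\D$, then $\zeta$ is a singularity. Conversely, let $\zeta$ be a singularity as in (a). By Lemma~\ref{lem:regular}, $g(r\zeta)$ has no limit point on $S^1$, so $f(\phi(r\zeta))$ stays in a compact subset of $V$. As $f(\partial U)\subset\partial V$, it follows that $\phi(r\zeta)\to\infty$.

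For (b), take $v_n$ from Proposition~\ref{prop:nec} and Lemma~\ref{lem:cutoff}. By (C2), there is a cut-off sequence $(\eta_n)$ vanishing near $\Sigma(g)$. We may take $\E(\eta_n)$ so small, compared with the valence of $g$ on $G_n$, that $u_n=\min(v_n,\eta_n\circ g)$ is again a cut-off sequence. By (C2), it is enough to show that $u_n$ vanishes near $\Sing(g)$.

So suppose that $z_k\to\zeta\in S^1$ and $u_n(z_k)>0$. By Lemmas~\ref{lem:cutoff} and~\ref{lem:lifts}(a), all but finitely many $z_k$ lie in one set $H_m$. This set then also contains the radius $[0,\zeta)$. By Lemma~\ref{lem:lifts}(c), $g(z_k)$ and $g(r\zeta)$ have a common limit $\xi\in S^1$. Since $\eta_n(g(z_k))>0$, we have $\xi\notin\Sigma(g)$. Hence $\zeta\notin\Sing(g)$ by Lemma~\ref{lem:regular}.
\end{proof}

Theorem~\ref{theo:tracts} follows from a non-dynamical statement.

\begin{proposition}\label{prop:tracts}
Let $g$ be as in \eqref{eq:g}, where $f\in\B$ has $N$ tracts. Suppose that the set $\Theta=\{\xi\in S^1\colon\psi(r\xi)\to\infty\}$ is dense in $S^1$. Then $g$ has at most $N$ singularities.
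\end{proposition}
\begin{proof}
We use two known facts. First, $g$ maps every neighbourhood of a singularity onto a dense subset of $\D$ \cite[Theorem~II.6.6]{Garnett}. Second, for any domain $W$, the image of a component of $f^{-1}(W)$ omits at most one point of $W$ \cite[Theorem~4$'$]{Heins57}.

\begin{claim}
Every open arc $I\subset S^1$ contains the landing point of a curve in $\D$ along which $f\circ\phi\to\infty$.
\end{claim}
\begin{proof}
Join two points of $I$, at which $\phi$ has finite angular limits, by a geodesic. This cuts off a hyperbolic half-plane $P$ over a closed subarc of $I$. Let $t$ be larger than the supremum of $|f\circ\phi|$ on the geodesic.

If the interior of the subarc contains a singularity, then $g(P)$ is dense in $\D$, and we take any $\xi\in\Theta$. Otherwise $g(P)$ contains a one-sided neighbourhood of an arc of $S^1$, and we take $\xi\in\Theta$ inside that arc. For $n\geq0$, let $V_n$ be the component of $V\cap\{|w|>t+n\}$ that contains $\psi(r\xi)$ for $r$ close to $1$. In both cases some component $U_0$ of $f^{-1}(V_0)$ meets $\phi(P)$. By the choice of $t$, we have $U_0\subset\phi(P)$.

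By the second fact, we can choose inductively components $U_{n+1}\subset U_n$ of $f^{-1}(V_{n+1})$. Let $\gamma$ be a curve in $U_0$ that is eventually in every $U_n$. Then $f\to\infty$ on $\gamma$, so $\gamma$ tends to infinity. Hence $\phi^{-1}(\gamma)$ lands at a point of $\overline P\cap S^1\subset I$ \cite[Proposition~2.14]{Pom}.
\end{proof}

Suppose that $g$ has $N+1$ singularities. The claim gives a curve for each of the $N+1$ arcs between them. Define the tracts using some $R>|\psi(0)|$. The $\phi$-images of two of our curves, $\gamma_1$ and $\gamma_2$ say, eventually lie in the same tract $T$. We may take $\gamma_1$ and $\gamma_2$ to be simple, disjoint and contained in $T$.

The two landing points separate two singularities $\zeta$ and $\zeta'$. Choose $z_k\to\zeta$ and $z_k'\to\zeta'$ such that $g(z_k)\to0$ and $g(z_k')\to0$. The points $p_k=\phi(z_k)$ and $p_k'=\phi(z_k')$ tend to infinity, and lie outside $\overline T$ for large $k$.

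Connecting $\gamma_1$ to $\gamma_2$ within $U$, we obtain a Jordan curve $\Gamma$ through $\infty$ that separates $p_k$ from $p_k'$ for large $k$. Connecting them within $T$ instead, we obtain a Jordan curve $\Gamma'\subset T\cup\{\infty\}$. The two curves differ by a bounded cycle. Counting intersections modulo $2$, we see that $\Gamma'$ also separates $p_k$ from $p_k'$ for large $k$. But $T$ is a Jordan domain on the sphere, so $\C\setminus\overline T$ is connected. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:tracts}]
Functions in $\B$ have no Baker domains \cite{EL}. Baker and Dom\'inguez \cite[Theorem~1.1]{BD} proved that $\Theta$ is dense for every invariant Fatou component, other than a Baker domain, from which infinity is accessible. So Proposition~\ref{prop:tracts} applies.
\end{proof}

\section{Functions with few singularities}\label{sec:tame}

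A function that is holomorphic on $\overline\D$ becomes a polynomial after a conformal change of variable; see \cite{Richards,RY}. We now prove a transcendental version of this fact. As in Bishop's work \cite{Bishop}, we extend a model quasiregularly and then straighten it. We need no control of singular values, so Carleman approximation can take the place of folding.

A \emph{smooth region} is a closed set $X\subset\C$ that is a smooth surface with boundary, and has no compact boundary component. The following is a special case of the Carleman approximation theorem of Manne, Wold and {\O}vrelid \cite{MWO}; see also \cite{FFW}. That theorem applies to closed totally real submanifolds that are holomorphically convex and have bounded exhaustion hulls. A locally finite union of disjoint, properly embedded lines in $\C$ has these properties.

\begin{theorem}\label{theo:carleman}
Let $X$ be a smooth region, $F\colon\partial X\to\C$ a smooth function, and $\delta\colon\partial X\to(0,\infty)$ continuous. Then there is an entire function $P$ such that $e=(P-F)|_{\partial X}$ satisfies $|e|+|e'|<\delta$, where $e'$ is the derivative with respect to arc length.
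\end{theorem}

\begin{lemma}\label{lem:extend}
Let $X$ be a smooth region. Suppose that $F$ is quasiregular on a neighbourhood of $X$, and holomorphic with $F'\ne0$ near $\partial X$. Let $N$ be a neighbourhood of $\partial X$ in $X$, and let $\delta\colon X\to(0,\infty)$ be continuous. Then there is a quasiregular map $h\colon\C\to\C$, holomorphic outside $X$, such that $h=F$ on $X\setminus N$ and $|h-F|<\delta$ on $X$.
\end{lemma}
\begin{proof}
Choose a collar, that is, a proper smooth embedding $c\colon\partial X\times[0,1]\to N$ with $c(x,0)=x$. We may assume that $F$ is holomorphic with $F'\ne0$ on it. Given an entire function $P$, let $e=(P-F)|_{\partial X}$. Define $\tilde e(c(x,t))=(1-t)e(x)$ on the collar, and $\tilde e=0$ on the rest of $X$.

At $c(x,t)$, the function $\tilde e$ and its first derivatives are bounded by $\Lambda(x)(|e(x)|+|e'(x)|)$, where $\Lambda$ is continuous and independent of $P$. So Theorem~\ref{theo:carleman} provides $P$ such that $|\tilde e|<\delta$ and $|\tilde e_z|,|\tilde e_{\bar z}|\le|F'|/3$ on the collar. Set $h=F+\tilde e$ on $X$, and $h=P$ elsewhere. Then $h$ is locally Lipschitz near the collar, and $|h_{\bar z}|\le|h_z|/2$ on it. Hence $h$ is quasiregular.
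\end{proof}

We shall apply the lemma after pushing $\partial X$ slightly outwards, avoiding the critical points of $F$. This gives a smooth region $X^+$ with $X\subset\inter X^+$. If we take $N=X^+\setminus X$, then $h=F$ on all of $X$.

Next we send a set of zero capacity to infinity. Let $E\subset\R$ be compact, non-empty and of zero capacity. By Evans' theorem \cite[Section~5.5]{Ransford}, there is a probability measure $\nu$ on $E$ with $\int\log|z-t|\,d\nu(t)\to-\infty$ as $z\to E$. For $\eps>0$, define
\begin{equation}\label{eq:finger}
\lambda_\eps(z)=z+\eps\Bigl(3\pi i-\log(z+i)-\int\log(z-t)\,d\nu(t)\Bigr)\quad\text{for }z\in\overline\HH\setminus E.
\end{equation}

\begin{lemma}\label{lem:finger}
The map $\lambda_\eps$ extends holomorphically across $\R\setminus E$, and is a proper embedding of $\overline\HH\setminus E$ into $\C$ whose image is a smooth region. We have $\pi\eps\le\Im\lambda_\eps(z)-\Im z\le3\pi\eps$. Outside any fixed neighbourhood of $E$, we have $|\lambda_\eps(z)-z|\le K\eps\log(2+|z|)$.
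\end{lemma}
\begin{proof}
The extension and the estimates are immediate. Since $\Re\lambda_\eps\to+\infty$ at $E$, the map is proper. We have $\Im\lambda_\eps'>0$ on $\overline\HH\setminus E$. Integrating along a straight segment, we see that two different points that are not both real have different images. On $\R\setminus E$, the function $\Im\lambda_\eps$ is strictly increasing.
\end{proof}

\begin{proposition}\label{prop:tame}
Suppose that $F\colon\D\to\C$ is holomorphic and non-constant, and extends holomorphically across $S^1\setminus E$, where $E$ is compact and $\capa E=0$. Then $F=f\circ\phi$, where $f$ is entire and $\phi$ is univalent and unbounded.
\end{proposition}
\begin{proof}
We may replace $\D$ by $\HH$, and assume that $E$ is a non-empty compact subset of $\R$. The function $F\circ\lambda_1^{-1}$ is holomorphic near the smooth region $X=\lambda_1(\overline\HH\setminus E)$. By Lemma~\ref{lem:extend}, it extends from $X$ to a quasiregular map $h$ of the plane. Write $h=f\circ\chi$, where $f$ is entire and $\chi\colon\C\to\C$ is quasiconformal. Then $\chi$ is conformal on $\inter X$, and we take $\phi=\chi\circ\lambda_1$.
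\end{proof}

\begin{lemma}\label{lem:component}
Suppose that $f\circ\phi=\psi\circ g$, where $f$ is entire, $g$ is inner, and $\phi$ and $\psi$ are univalent on $\D$. Then $\phi(\D)$ is a component of $f^{-1}(\psi(\D))$.
\end{lemma}
\begin{proof}
Let $\tilde\phi$ be a Riemann map of the component that contains $\phi(\D)$, and put $\lambda=\tilde\phi^{-1}\circ\phi$. Then $g=\tilde g\circ\lambda$ for a holomorphic self-map $\tilde g$ of $\D$, so $\lambda$ is inner. A univalent inner function is an automorphism, by Frostman's theorem \cite[Theorem~II.6.4]{Garnett}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}(a)]
Apply Proposition~\ref{prop:tame} to $F=g$, and Lemma~\ref{lem:component} with $\psi=\id$. The function $f$ is bounded on the unbounded set $\phi(\D)$, so it is transcendental. The second statement now follows from Theorem~\ref{theo:sing}(b).
\end{proof}

\section{Proof of Theorem~\ref{theo:main}}\label{sec:wild}

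It remains to show that (Q) is sufficient. Every point of $S^1$ may be a singularity, so Proposition~\ref{prop:tame} does not apply directly. We shall take $V$ to be a radially slit plane, chosen so that the obstructions to continuing $g^{-1}$ are carried off to infinity. We then fill in the slits on the Riemann surface of $\psi\circ g$, and reopen enough of them to make the proposition applicable.

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Suppose that $g$ satisfies (Q). By Corollary~\ref{cor:sharp}(a), we may assume that $g$ is not a finite Blaschke product, and so has infinite valence. Set $C=\{z\in\D\colon\rho(z)\le1\}$. For a probability measure $\mu$ on $S^1$, consider the positive harmonic function
\[ p_\mu(z)=\int\log\frac{2}{|z-\zeta|}\,d\mu(\zeta). \]

\begin{claim}[Claim 1]
There is a purely atomic probability measure $\nu$, with support $S^1$, such that for each $m$ we have $p_\nu(g(z))\to\infty$ as $|z|\to1$ in $C\cap H_m$.
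\end{claim}
\begin{proof}
Let $I(z)=\{\zeta\in S^1\colon|\zeta-z|\le2(1-|z|)\}$, and note that $\hm(z,I(z))\ge c$ for an absolute constant $c>0$. If $z\in C$ and $\zeta\in I(z)$, then $\rho(|z|\zeta)\le K$ by Lemma~\ref{lem:rho}. So by (Q) there are radii $r_n\nearrow1$ such that the compact set
\[ E_n=\bigcup\{I(z)\colon z\in C,\ r_n\le|z|\le r_{n+1}\} \]
has capacity less than $\exp(-4^n)$. The zeros of a Fekete polynomial of large degree \cite[Section~5.5]{Ransford} give a finitely supported probability measure $\mu_n$ on $S^1$ with $p_{\mu_n}\ge4^n$ on $E_n$. Then $p_{\mu_n}(z)\ge c4^n$ for $z\in C$ with $r_n\le|z|\le r_{n+1}$. Setting $\mu=\sum_{n\geq1}2^{-n}\mu_n$, we obtain $p_\mu(z)\to\infty$ as $|z|\to1$ in $C$.

Fix $m$, and move each atom $\zeta$ of $\mu$ to the point $\xi$ given by Lemma~\ref{lem:lifts}(c). The resulting measure $\nu_m$ satisfies $p_{\nu_m}(g(z))\ge\alpha p_\mu(z)-K$ on $H_m$. Let $\nu$ be a convex combination, with positive weights, of all the $\nu_m$ and of point masses at a countable dense set.
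\end{proof}

Now define
\[ \psi(w)=w\exp\Bigl(-2\int\log(1-\overline\zeta w)\,d\nu(\zeta)\Bigr),\qquad V=\psi(\D),\qquad F=\psi\circ g. \]
The function $\psi$ is univalent and starlike \cite[Section~3.6]{Pom}, and $|\psi(w)|=\frac14|w|e^{2p_\nu(w)}$. So $\C\setminus V$ is a union of closed radial half-lines, which we call \emph{slits}.

The function $\arg(\psi(w)/w)$ is the Poisson integral of $\vartheta(t)-t$, where $\vartheta$ is a distribution function of $2\pi\nu$. Hence the limit values of $\arg\psi$ at $e^{it}$ lie in $[\vartheta(t-),\vartheta(t+)]$. Since $\nu$ has full support, these intervals partition $\R/2\pi\mathbb Z$. So each direction $\theta$ determines a point $\xi(\theta)\in S^1$ such that
\begin{equation}\label{eq:direction}
\text{if $|w_k|\to1$ and $\arg\psi(w_k)\to\theta$, then $w_k\to\xi(\theta)$.}
\end{equation}
If $\xi(\theta)$ is an atom, then $\psi\to\infty$ at $\xi(\theta)$, so there is no slit in direction $\theta$. As $\nu$ is purely atomic, this applies to almost every $\theta$. Thus $\C\setminus V$ has zero area.

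We next fill in the slits. A \emph{box} is a set $Q=\{re^{i\theta}\colon s<r<t,\ \theta\in J\}$, where $0<s<t<\infty$, $J$ is an open interval of length less than $\pi$, and $se^{i\theta}\in V$ for all $\theta\in J$. Then $Q\cap V$ is connected, and a non-empty intersection of two boxes is a box. A \emph{sheet} is a box $Q$ together with a holomorphic map $\beta\colon Q\cap V\to\D$ such that $F\circ\beta=\id$. For two sheets $(Q,\beta)$ and $(Q',\beta')$, the maps $\beta$ and $\beta'$ agree either everywhere or nowhere on $Q\cap Q'\cap V$.

For every sheet, glue a copy of $Q$ to $\D$ using $\beta$. Identify the copies belonging to two sheets over $Q\cap Q'$ exactly when their maps agree. By the preceding dichotomy, the result is a connected Hausdorff space. It is therefore a Riemann surface $\RS\supset\D$. The function $F$ extends holomorphically to $\RS$, and is a chart on each sheet. The set $\RS\setminus\D$ has zero area.

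A box that meets a slit contains its tip and all points in between. So each point of $\RS\setminus\D$ lies on a unique maximal lift, under $F$, of an initial segment of a slit. We call these lifts \emph{hairs}. Since $F$ is a chart near every point of $\RS\setminus\D$, each hair is a closed half-line that tends to infinity in $\RS$.

\begin{claim}[Claim 2]
$\RS$ is simply connected.
\end{claim}
\begin{proof}
Divide a given loop into arcs, each lying in $\D$ or in a sheet. A division point on a hair can be moved down this hair, and just past its tip into $\D$, without leaving either adjacent sheet. An arc in a sheet $Q$ can then be deformed, with fixed endpoints, into the connected set $Q\cap V$. So the loop is homotopic to a loop in $\D$.
\end{proof}

Let $v_n$ and $G_n$ be as in Lemma~\ref{lem:cutoff}.

\begin{claim}[Claim 3]
For all $n$ and $t$, the set $\{z\in G_n\colon|F(z)|\le t\}$ is relatively compact in $\RS$.
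\end{claim}
\begin{proof}
Consider a sequence $(z_k)$ in this set with $|z_k|\to1$. After passing to a subsequence, $F(z_k)$ converges to some $w_*=|w_*|e^{i\theta}$, and all $z_k$ are endpoints of lifts from one point $a$, along which $\rho\ge2$. Take $m$ from Lemma~\ref{lem:lifts}(a). Then $z_k\in H_m$, so $|g(z_k)|\to1$. Thus $w_*$ lies on a slit, and $g(z_k)\to\xi=\xi(\theta)$ by \eqref{eq:direction}. By \eqref{eq:open}, the geodesic ray $[g(a),\xi)$ lies in $\Omega_a$.

It is enough to find a box $Q\ni w_*$ with $\psi^{-1}(Q\cap V)\subset\Omega_a$. Indeed, $(Q,\beta_a\circ\psi^{-1})$ is then a sheet, and $z_k=\beta_a(g(z_k))$ converges in this sheet.

Suppose that there is no such box. Take boxes that shrink to the segment between $w_*$ and the tip of its slit. We obtain points $w_j\notin\Omega_a$ such that $\psi(w_j)$ is bounded and, by \eqref{eq:direction}, $w_j\to\xi$. Let $w_j'$ be the first point of $[g(a),w_j]$ outside $\Omega_a$. Since $\Omega_a$ is open and contains $[g(a),\xi)$, we have $w_j'\to\xi$.

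The lift of $[g(a),w_j')$ has finite hyperbolic length, by Lemma~\ref{lem:rho}. So it has an endpoint $z_j'\in\D$, and $\rho(z_j')=1$ by the choice of $w_j'$. Thus $z_j'\in C\cap H_m$. Also $g(z_j')=w_j'$, so $|z_j'|\to1$. By Claim~1, $p_\nu(w_j')\to\infty$.

On the other hand, $w_j'$ is within distance $d(0,g(a))$ of the segment $[0,w_j]$. On this segment, $p_\nu\le p_\nu(w_j)+\log2$, which is bounded because $\psi(w_j)$ is. By Harnack's inequality, $p_\nu(w_j')$ is bounded. This is a contradiction.
\end{proof}

There are compactly supported Lipschitz functions $\eta_n\colon\C\to[0,1]$, equal to $1$ on $\{|w|\le n\}$, with $\E(\eta_n)$ as small as we wish. Since $F$ has bounded valence on $G_n$, we can arrange that
\[ u_n=\min(v_n,\eta_n\circ F) \]
is a cut-off sequence on $\D$. By Claim~3, each $u_n$ vanishes outside a compact subset of $\RS$. In particular $\RS\ne\D$, since otherwise (C2) would give $\capa S^1=0$.

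\begin{claim}[Claim 4]
There are a non-empty, locally finite union $Z$ of closed terminal subarcs of hairs, and locally Lipschitz functions $\tilde u_n\colon\RS\setminus Z\to[0,1]$, with the following properties. Each $\tilde u_n$ vanishes outside a compact subset of $\RS$, we have $\tilde u_n\to1$ locally uniformly, and $\E(\tilde u_n)\to0$.
\end{claim}
\begin{proof}
Choose hairs $\sigma_1,\sigma_2,\dots$ whose union is dense in $\RS\setminus\D$, and set $Y_k=\RS\setminus(\sigma_1\cup\dots\cup\sigma_k)$. By Claim~2 we may regard $\RS$ as a plane domain. The $Y_k$ are simply connected and decrease, with kernel $\D$. By the Carath\'eodory kernel theorem, the normalised conformal isomorphisms $\chi_k\colon Y_k\to\D$ converge to the identity on $\D$, and hence almost everywhere on $\RS$.

Exhaust $\RS$ by compact sets $L_1\subset L_2\subset\dotsb$, with $L_1\subset\D$, each of which meets every hair in an initial subarc or not at all. For this we may use finite unions of closed discs in $\D$ and of closures of smaller boxes inside sheets.

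Fix $n$, and let $\eta\colon\RS\to[0,1]$ be smooth, compactly supported, and equal to $1$ near $L_n$. By dominated convergence, we can choose $u=u_j$ such that
\[ \|\nabla u\|_2+\|(1-u)\nabla\eta\|_2<1/n. \]
Let $\tilde\eta\colon\RS\to[0,1]$ be smooth, compactly supported, and equal to $1$ near the supports of $\eta$ and $u$. Put
\[ \tilde u_n=\eta+(\tilde\eta-\eta)\cdot(u\circ\chi_k). \]
By conformal invariance of the Dirichlet integral,
\[ \|\nabla\tilde u_n\|_2\le\|\nabla u\|_2+\|(1-u\circ\chi_k)\nabla\eta\|_2+\|(u\circ\chi_k)\nabla\tilde\eta\|_2. \]
As $k\to\infty$, the second term tends to $\|(1-u)\nabla\eta\|_2$ and the third to zero. So we can fix $k$ such that $\|\nabla\tilde u_n\|_2<1/n$.

Since $\tilde u_n=1$ near $L_n$, this function is defined and locally Lipschitz outside $Z_n=\bigcup_{i\le k}\overline{\sigma_i\setminus L_n}$. As $Z_n$ avoids $\inter L_n$, the union $Z=\bigcup_nZ_n$ is locally finite.
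\end{proof}

The surface $\RS\setminus Z$ is simply connected and hyperbolic, and contains $\D$. Let $\chi\colon\D\to\RS\setminus Z$ be a conformal isomorphism. Let $E$ be the set of $\zeta\in S^1$ such that $\chi(z)$ tends to infinity in $\RS$ as $z\to\zeta$.

If $\zeta\notin E$, then $\chi$ has a limit value $x\in Z$ at $\zeta$. Near $x$, the function $F$ is a chart in which $Z$ is a straight segment, either passing through $x$ or ending there. By the reflection principle (after taking a square root in the second case), $\chi$ is continuous on $\overline\D$ near $\zeta$, and $F\circ\chi$ extends holomorphically across $\zeta$. In particular, $E$ is compact. The functions $\tilde u_n\circ\chi$ form a cut-off sequence and vanish near $E$, so $\capa E=0$.

By Proposition~\ref{prop:tame}, $F\circ\chi=f\circ\phi_1$ with $f$ entire and $\phi_1$ univalent. Let $\phi$ be the restriction of $\phi_1\circ\chi^{-1}$ to $\D\subset\RS\setminus Z$. Then $f\circ\phi=\psi\circ g$, and $f$ is transcendental because $g$ has infinite valence. By Lemma~\ref{lem:component}, $g$ is associated to $f$. Together with Proposition~\ref{prop:nec}, this proves the theorem.
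\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}(b)]
Let $b_n$ be the factors of the Blaschke product $g$, and put $\delta_n=1-|a_n|$. Let $O_N$ be the union, over $n\ge N$, of the arcs $\{\zeta\in S^1\colon|\zeta-a_n|<\delta_n^{1/4}\}$. The set function $1/\log(2/\capa)$ is countably subadditive on $S^1$ \cite[Theorem~5.1.4]{Ransford}, so $\capa O_N\to0$.

On the compact set $\{r\zeta\colon0\le r\le1,\ \zeta\in S^1\setminus O_N\}$ we have $|1-\overline{a_n}z|\ge\delta_n^{1/4}/2$ for $n\ge N$. Hence $|b_n-1|$ and $|b_n'|$ are at most $8\delta_n^{1/2}$ there, and these bounds are summable. So $g$ and $g'$ extend continuously to this set, with $|g|=1$ and $|g'|=\sum|b_n'|>0$ on $S^1\setminus O_N$. Therefore
\[ 1-|g(r\zeta)|\le\int_r^1|g'(t\zeta)|\,dt=(1+o(1))(1-r)|g'(r\zeta)|, \]
uniformly for $\zeta\notin O_N$. This gives (Q), and Theorem~\ref{theo:main} applies.

The singularities of $g$ are the accumulation points of its zeros. Given a non-empty compact set $E\subset S^1$, take $a_n=(1-e^{-2^n})\zeta_n$, where the points $\zeta_n\in E$ accumulate at every point of $E$. For $E=\emptyset$, take a finite product.
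\end{proof}

\section{Inner functions of invariant Fatou components}\label{sec:dyn}

In this section we prove Theorem~\ref{theo:dyn}, using standard techniques of quasiconformal surgery \cite{BF}. Necessity follows from Theorem~\ref{theo:sing}(b). So let $g$ be a non-M\"obius inner function such that $S(g)$ is compact and $\capa\Sing(g)=0$. We conjugate $g$ to a self-map of $\HH$, and write $z=x+iy$. There are two cases.

\emph{Case 1: $g$ has a fixed point.} We choose coordinates in which $\infty$ is not a singularity. Let $A'$ be a closed hyperbolic disc around the fixed point that contains $S(g)$, and let $A$ be a larger such disc.

\emph{Case 2: $g$ has no fixed point.} We place the Denjoy--Wolff point at $\infty$. It is not a singularity, by Lemma~\ref{lem:regular}. After rescaling, $S(g)\subset A'=\{y\ge2\}$, and we put $A=\{y\ge1\}$.

In both cases $A$ and $A'$ are forward invariant. Hence every iterate $g^n$ is a covering map over $\HH\setminus A'$. Let $E\subset\R$ consist of $0$, the singularities of $g$, and its real poles. This set is compact and has zero capacity.

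\begin{lemma}\label{lem:model}
There is a smooth proper embedding $\omega\colon\overline\HH\setminus E\to\C$, whose image is a smooth region $X\subset\HH$, with the following properties.
\begin{enumerate}[(a)]
\item $\omega$ is quasiconformal, is the identity on $A$, and extends conformally across $\R\setminus E$. In Case~2, $\omega(z)-z\to0$ as $z\to\infty$.
\item Let $F=g\circ\omega^{-1}\colon X\to\C$. An $F$-orbit that meets a point where $F$ is not holomorphic remains in $X$, and the product of the dilatations of $F$ along it is bounded independently of the orbit.
\end{enumerate}
\end{lemma}
\begin{proof}
In Case~1, the Schwarz lemma gives a closed hyperbolic disc $A''$ around the fixed point, larger than $A$, with $g(A'')\subset A$. Let $\eta$ be a smooth function that equals $0$ near $A$, and $1$ outside a compact subset of $\inter A''$. With $\lambda_\eps$ as in \eqref{eq:finger}, set $\omega=\id+\eta\cdot(\lambda_\eps-\id)$. For small $\eps$, this map is $C^1$-close to the identity on $A''$, and so is an embedding with the same image as $\lambda_\eps$. The map $F$ fails to be holomorphic only on $\omega(A''\setminus A)$. It sends this set into $A$, where $F=g$.

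In Case~2 we need the perturbation to decay at infinity. The function $q=\sinh$ maps $\{0\le y<\pi/2\}$ bijectively onto $\overline\HH\setminus[i,i\infty)$. Let $\lambda_\eps$ be the map \eqref{eq:finger} for the set $q(E)$, and define
\[ \tilde\omega=q^{-1}\circ\lambda_\eps\circ q\quad\text{on }\{0\le y\le5/4\}\setminus E. \]
For $z$ in this strip, the point $s=q(z)$ has distance at least $c(1+|s|)$ from $[i,i\infty)$, for some $c>0$. If $\Im s\le1/2$, then $\Im\lambda_\eps(s)<1$ for small $\eps$. Otherwise $|\lambda_\eps(s)-s|\le K\eps\log(2+|s|)$. So $\tilde\omega$ is well defined for small $\eps$, and it is a proper embedding with values in $\HH$. Since $(q^{-1})'(s)=(1+s^2)^{-1/2}$, we obtain
\begin{equation}\label{eq:decay}
|\tilde\omega(z)-z|\le K\eps e^{-|x|/2}
\end{equation}
outside any fixed neighbourhood of $E$. By Cauchy's estimate, a bound of the same form holds for $|\tilde\omega'-1|$ when $1/4\le y\le1$.

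Set $\omega(z)=z+\eta(y)(\tilde\omega(z)-z)$, where $\eta$ is smooth, $\eta=1$ for $y\le1/2$, and $\eta=0$ for $y\ge1$. For small $\eps$, this map is $C^1$-close to the identity on $\{y\ge1/4\}$. On $\{y\le1/2\}$ it equals $\tilde\omega$, which maps $\{y<1/4\}$ below the image of $\{y=1/4\}$. So $\omega$ is an embedding that satisfies (a).

By Julia's lemma, the harmonic function $\Im g(z)-y$ is non-negative. It is positive because $g$ is not a translation. By Harnack's inequality, it is at least $c'/(1+x^2)$ for $1/4\le y\le1$, where $c'>0$. Let $K_F$ denote the dilatation of $F$. For small $\eps$, it follows from \eqref{eq:decay} that
\[ \Im F(w)-\Im w\ge\frac{c'}{2(1+x^2)}\ge\log K_F(w)\quad\text{for }w=\omega(z),\ \tfrac14\le y\le1. \]
So the half-plane $\{\Im w\ge3/8\}\subset X$ is forward invariant, and imaginary parts increase along orbits in it. The map $F$ is holomorphic outside the strip $\{3/8\le\Im w\le1\}$. Hence the sum of $\log K_F$ along any orbit is at most $1+\sup\log K_F$.
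\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:dyn}]
Take $\omega$, $X$ and $F$ from Lemma~\ref{lem:model}. Then $F$ extends holomorphically across $\partial X$, and $F(\partial X)\subset\R$. We first extend $F$ to the plane, in such a way that all new dilatation falls into a trap.

Choose a smooth function $\tau\colon\R\to(0,\infty)$ such that $T=\{y\le\tau(x)\}$ is disjoint from $X$, and let $T_0=\{y\le\tau(x)/2\}$. Enlarge $X$ to a smooth region $X^+$, disjoint from $T$, such that $F'\ne0$ on $\partial X^+$ and $F(X^+\setminus\inter X)\subset\inter T_0$. On $T$, define $F(z)=-2i+\delta/(z-z_0)$. Here $z_0\in A$, and $\delta>0$ is so small that $|F+2i|<1/2$ on $T$.

Apply Lemma~\ref{lem:extend} to $X^+\cup T$, with $N=(X^+\setminus X)\cup(T\setminus T_0)$. We obtain a quasiregular map $h\colon\C\to\C$ that equals $F$ on $X\cup T_0$, and we may arrange that $h(N)\subset T_0$ and $|h+2i|<1$ on $T$. So $T$ lies in the basin of an attracting fixed point near $-2i$, and so does $\partial X$.

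An orbit that enters $N$ stays from then on in $T_0$, where $h$ is holomorphic. Together with Lemma~\ref{lem:model}(b), this shows that the iterates of $h$ are uniformly quasiregular. By Sullivan's straightening theorem \cite[Chapter~5]{BF}, such a map is quasiconformally conjugate to an entire function $f_0$. As $h$ is bounded on $T$, the function $f_0$ is transcendental. We use the conjugacy to speak of Fatou components of $h$.

\begin{claim}
There is a quasiconformal homeomorphism $\Phi$ from $\HH$ onto an invariant Fatou component $U$ of $h$, such that $h\circ\Phi=\Phi\circ g$ and $\Phi=\id$ on $A$.
\end{claim}
\begin{proof}
Restrict $\omega$ to $\HH$. There is a homotopy from the identity to $\omega$ that is stationary on $A$ and maps $\HH\setminus\inter A$ into itself. Indeed, we may interpolate linearly, using logarithmic polar coordinates on this annulus in Case~1. Lift the homotopy under $g^n$, starting at the identity. We obtain continuous maps $\omega_n\colon\HH\to\HH$ such that
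\[ \omega_0=\omega,\qquad g\circ\omega_{n+1}=\omega_n\circ g,\qquad\omega_n=\id\text{ on }g^{-n}(A). \]
By path lifting, $\omega_n$ maps each fibre $g^{-n}(w)$ bijectively onto $g^{-n}(\omega(w))$. It follows that $\omega_n$ is injective, and that
\begin{equation}\label{eq:fibres}
\omega_{n+1}(g^{-1}(w))=g^{-1}(\omega_n(w))\quad\text{for }w\in\HH.
\end{equation}

Next we show that $\omega_n(z)\to z$ for every $z\in\HH$. This is clear if the orbit of $z$ enters $A$. Otherwise we are in Case~2, and $g^n(z)$ tends to infinity within the strip $\{\Im z\le y<1\}$. By Lemma~\ref{lem:model}(a), the length of the segment from $g^n(z)$ to $\omega(g^n(z))$, in the hyperbolic metric of $\HH\setminus A'$, tends to zero. By the Schwarz lemma, so does the length in $\HH$ of its lift under $g^n$.

Set $\Phi_n=\omega_0\circ\dots\circ\omega_{n-1}$. Since $h\circ\omega=g$, we have $h\circ\Phi_{n+1}=\Phi_n\circ g$, and hence $h^n\circ\Phi_n=g^n$. So the $\Phi_n$ are uniformly quasiconformal embeddings, equal to the identity on $A$. A subsequence converges to a quasiconformal embedding $\Phi\colon\HH\to\HH$. Along this subsequence, $\Phi_{n+1}=\Phi_n\circ\omega_n$ has the same limit. Thus $h\circ\Phi=\Phi\circ g$. By Montel's theorem, the forward-invariant domain $\Phi(\HH)\subset\HH$ lies in an invariant Fatou component $U$.

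Orbits in $A$ stay in $A$, so $U$ is disjoint from the basin that contains $\partial X$. Hence $U\subset\omega(\HH)=\Phi_1(\HH)$. Suppose that $U\subset\Phi_n(\HH)$, and let $\omega(z)\in U$. Then $g(z)=h(\omega(z))\in\Phi_n(\HH)$. By \eqref{eq:fibres}, $z$ lies in the image of $\omega_1\circ\dots\circ\omega_n$, so $\omega(z)\in\Phi_{n+1}(\HH)$. By induction, $U\subset\Phi_n(\HH)$ for all $n$.

The maps $\Phi_n^{-1}\colon U\to\HH$ are uniformly quasiconformal, and equal the identity on $A$. Along a further subsequence they converge to an embedding $U\to\HH$, which is a right inverse of $\Phi$. So $\Phi(\HH)=U$.
\end{proof}

By the claim, $g$ is quasiconformally conjugate to the restriction of $f_0$ to an invariant Fatou component $U_0$. Push the standard conformal structure of $\HH$ forward to $U_0$. Pull it back to the iterated preimages of $U_0$, and use the standard structure elsewhere. This structure is invariant under $f_0$ and has bounded dilatation. Straightening it, we obtain a transcendental entire function to which $g$ is dynamically associated. In Case~2, orbits in $A$ tend to infinity, so the Fatou component is a Baker domain.
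\end{proof}

\end{document}
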